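\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\def\A{\mathbb{A}}\def\E{\mathbb{E}}\def\F{\mathbb{F}}\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\bO{\mathbf{O}}\def\bL{\mathbf{L}}\def\bF{\mathbf{F}}
\def\g{\mathfrak{g}}\def\h{\mathfrak{h}}\def\fu{\mathfrak{u}}
\def\one{\mathbf{1}}\def\e{\epsilon}

\title[The Geometric Ramsey Theorem in dimension two]{Spherical configurations over prime fields: the Geometric Ramsey Theorem in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\equiv 1\pmod 4$ be a large prime. We prove that every subset of $\F_p^2$ of density $\e$ contains a positive proportion of the congruent copies of every configuration of $n$ points on a circle. The proportion and the threshold for $p$ depend only on $n$ and $\e$. The proof also covers $\F_p^d$ for all $d\geq 3$, with no congruence condition. Sun had obtained this conclusion in dimensions at least quadratic in $n$, with constants depending on the complexity of the configuration. The main new step is a sampling argument which controls averages over rotations of the plane by Gowers norms.
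\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Geometric Ramsey Theorem in low dimensions}
Erd\H{o}s et al.\ \cite{E73} showed that every Euclidean Ramsey set lies on a sphere. Graham \cite{Gra} conjectured the converse. P\'alv\"olgyi \cite{Pal} has recently refuted this, while Magyar and Sun \cite{MS} have proved a density version for large dilates in high dimensions. We study the density problem over prime fields.

Equip $\F_p^d$ with the form $|x|^2=x\cdot x$. A \emph{configuration} is an ordered finite set $X\subseteq\F_p^d$. It is \emph{spherical} if $|x-x_0|^2$ is constant on $X$ for some $x_0$. Its \emph{congruent copies} are the configurations $z+UX$, where $z\in\F_p^d$ and $U$ is orthogonal. Put $k=\dim\operatorname{span}(X-X)$ and $s=|X|-k$. Sun \cite[Theorem 1.1]{Sun} proved that if $X$ is spherical, $p$ is large and
$$d\geq\max\{(2s+12)(15s+423),\,4k^2+12k+7\},$$
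then every set of density $\e$ contains $\gg p^{(k+1)d-k(k+1)/2}$ congruent copies of $X$. His constants depend on the \emph{complexity} of $X$, that is, on the size of the coefficients in its affine relations. He asked whether this dependence can be removed, and how small $d$ can be \cite[Questions 1.2 and 1.3]{Sun}. We show that the theorem already holds in the plane.

\begin{thm}[Geometric Ramsey Theorem from dimension two]\label{main}
For all $n\in\N_+$ and $\e>0$ there are $p_0=p_0(n,\e)$ and $\delta=\delta(n,\e)>0$ with the following property. Let $p>p_0$ be a prime, and suppose that
$$d=2\text{ and }p\equiv 1\pmod 4,\qquad\text{or}\qquad d\geq 3.$$
Let $X\subseteq\F_p^d$ be any spherical configuration of $n$ points, and let $k=\dim\operatorname{span}(X-X)$. Then every $E\subseteq\F_p^d$ with $|E|\geq\e p^d$ contains at least $\delta p^{(k+1)d-k(k+1)/2}$ congruent copies of $X$.
\end{thm}

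Degenerate configurations and spheres of radius zero are allowed. Theorem \ref{main} answers Sun's first question. It answers the second for $p\equiv1\pmod 4$, because the statement fails for $d=1$: the set $\{0,2,\dots,p-3\}$ contains no copy of $\{0,1\}$. Sphericity cannot be dropped \cite[Lemma 17]{LMP}.

Before Sun's work, Parshall \cite{Par} treated non-degenerate simplices for $d>k$, and Lyall, Magyar and Parshall \cite{LMP} treated non-degenerate spherical configurations of $k+2$ points for $d\geq 2k+6$. For a cyclic quadrilateral, \cite{LMP} thus needs $d\geq10$ and \cite{Sun} needs $d\geq 7248$. In the plane, pairs of points were handled by Iosevich and Rudnev \cite{IR}. The planar results of \cite{BHIPR,CHISU} produce a positive proportion of the congruence classes of triangles, rather than a prescribed one.

Our constants are not explicit, and one case is left open. The estimates of Section \ref{s:gowers} need a nonzero vector of length zero, which $\F_p^2$ lacks when $p\equiv3\pmod4$.

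\begin{ques}
Does Theorem \ref{main} hold for $d=2$ and $p\equiv 3\pmod 4$?
\end{ques}

\subsection{Outline of the proof}
The Cauchy--Schwarz arguments of \cite{LMP,Sun} move one point of a configuration while fixing several others. This is impossible in the plane. In Section \ref{s:gowers} we use Lemma \ref{words} instead, which turns a correlation among several functions into a correlation among translates of one of them. Its proof borrows the random sampling of Katz and Trevisan \cite{KT} from the theory of locally decodable codes (see \cite{BDG} for the link with additive combinatorics). In suitable coordinates a rotation is $(x,y)\mapsto(ux,y/u)$. Two applications of the lemma remove the first coordinate, in the spirit of Bergelson's PET induction \cite{Ber}. What remains is invariant under dilations, and is therefore controlled by a Gowers norm.

Known concatenation and inverse theorems then reduce the problem to nilsequences. In Section \ref{s:laurent} we extend the equidistribution and factorization theory of Green and Tao \cite{GT12} to sequences involving both $u$ and $1/u$. In Section \ref{s:joint} we show that the joint orbit along the copies of $X$ contains the diagonal. Here we lift $X$ to the $p$-adic integers while keeping its algebraic relations, as in the work of Ax and Kochen \cite{AK}, and this is why complexity plays no role. Section \ref{s:proof} concludes with a weight concentrated near the diagonal, an idea from \cite[Section 6]{GT10} that is also used in \cite{Sun}. Appendix \ref{app} states the results we quote.

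\subsection{Notation}
We write $[n]=\{1,\dots,n\}$ and $V=\F_p^d$, and we set $1/0=0$ in $\F_p$. The letter $M$ denotes a non-degenerate homogeneous quadratic form on $V$, with orthogonal group $O(M)$ and bilinear form $\langle x,y\rangle=M(x+y)-M(x)-M(y)$. A vector $e\neq0$ is \emph{null} if $M(e)=0$. Every null vector $e$ has a \emph{partner}, meaning a null vector $e'$ with $\langle e,e'\rangle=1$. If there is a null vector, then the null vectors span $V$, since $e+w-M(w)e'$ is null whenever $w\perp e,e'$.

For a subspace $H\leq V$ and $f\colon V\to\R$, put
$$\|f\|_{U^s(H)}^{2^s}=\E_{z\in V}\E_{h\in H^s}\prod_{\omega\in\{0,1\}^s}f(z+\omega\cdot h).$$
These seminorms increase with $s$. We abbreviate $U^s(\F_pe)$ to $U^s(e)$. We use two standard consequences of the Cauchy--Schwarz inequality. First, if $F,F_1,\dots,F_K$ are functions of $a=(a_1,\dots,a_K)$, and $F_i$ is bounded by $1$ and independent of $a_i$, then
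\begin{equation}\label{box}
\Bigl|\E_aF(a)\prod_iF_i(a)\Bigr|^{2^K}\leq\E_{a^0,a^1}\prod_{\omega\in\{0,1\}^K}\mathcal C^{|\omega|}F(a_1^{\omega_1},\dots,a_K^{\omega_K}),
\end{equation}
where $\mathcal C$ is complex conjugation. Second, for distinct $t_1,\dots,t_l\in\F_p$ and $f_i\colon V\to[-1,1]$,
\begin{equation}\label{gvn}
\E_{\lambda\in\F_p}\Bigl|\E_z\prod_{i=1}^lf_i(z+\lambda t_ie)\Bigr|\leq\min_i\|f_i\|_{U^l(e)}.
\end{equation}

\section{Preliminary reductions}\label{s:red}

\subsection{A version for general quadratic forms}
We deduce Theorem \ref{main} from the following statement, whose constants may depend on $d$.

\begin{thm}\label{main2}
For all $d\geq2$, $n\in\N_+$ and $\e>0$ there is $\delta=\delta(d,n,\e)>0$ such that the following holds when $p$ is large in terms of $d,n,\e$. Suppose that $M$ has a null vector, that $x_1,\dots,x_n\in V$ are distinct with $M(x_1)=\dots=M(x_n)$, and that $E\subseteq V$ has $|E|\geq\e p^d$. Then
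\begin{equation}\label{count}
\E_{z\in V}\E_{U\in O(M)}\prod_{j=1}^n\one_E(z+Ux_j)\geq\delta.
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{main2}]
Under the hypotheses of Theorem \ref{main}, the form $M=|\cdot|^2$ has a null vector. Translate $X$ so that its sphere is centered at $0$.

We first remove the dependence on $d$. If $d>2n+3$, then $X$ lies in a non-degenerate subspace $V'$ of dimension $2n+3$, and $V'$ has a null vector. For a proportion at least $\e/2$ of the pairs $(z,U)$, the set $\{x\in V'\colon z+Ux\in E\}$ has density at least $\e/2$ in $V'$. Compose $x\mapsto z+Ux$ with a random rigid motion of $V'$, extended by the identity on $V'^\perp$. This gives \eqref{count} with the constant $\frac\e2\delta(2n+3,n,\e/2)$.

The left side of \eqref{count} is the proportion of the copies of $X$ which lie in $E$, so it remains to count all copies. An orthogonal group in dimension $m$ has order between $p^{\binom m2}$ and $3p^{\binom m2}$. Suppose that the radical of $\operatorname{span}(X-X)$ has dimension $l$, and put $m=d-k-l$. The pointwise stabilizer of this span is an extension of an orthogonal group in dimension $m$ by a group of order $p^{lm+\binom l2}$. So it has order at most $3p^{\binom{d-k}2}$. The number of copies is therefore at least
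$$\tfrac13p^{d+\binom d2-\binom{d-k}2}=\tfrac13p^{(k+1)d-k(k+1)/2}.\qedhere$$
\end{proof}

\subsection{Standing assumptions}\label{s:conv}
Suppose that Theorem \ref{main2} fails for some $d,n,\e$. Then there are data $M_p,x_{j,p},E_p$, indexed by an infinite set of primes, for which the left side of \eqref{count} tends to $0$. Fix a non-principal ultrafilter on this set. The symbol $\lim_p$ and the words ``most $p$'' refer to it, and we often omit the index $p$. We are in the \emph{singular case} if $d=2$ and $M(x_j)=0$ for most $p$, and in the \emph{regular case} otherwise.

A \emph{limit function} is a uniformly bounded sequence $f=(f_p)$ of functions $\F_p^d\to\R$. We put $\int f=\lim_p\E f_p$, and define $L^1$ norms and Gowers norms as limits in the same way. Up to null functions, the limit functions are the bounded measurable functions on the Loeb probability space of the ultraproduct of the $\F_p^d$. In particular they have conditional expectations.

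\section{Bounding averages over rotations by Gowers norms}\label{s:gowers}

\begin{thm}[Generalized von Neumann inequality on a hyperbola]\label{control}
For all $n\in\N_+$ and $\delta>0$ there are $s\in\N_+$ and $c>0$ such that the following holds when $p$ is large in terms of $n,\delta$. Let $e,e',c_j\in V$ and $\alpha_j\in\F_p$, let $\beta_1,\dots,\beta_n\in\F_p$ be distinct, and let $f_j,g_j\colon V\to[-1,1]$. Assume that
\begin{equation}\label{hyp1}
\E_{u\in\F_p}\Bigl|\E_z\prod_{j=1}^nf_j(z+c_j+\alpha_jue'+\beta_ju^{-1}e)\Bigr|\geq\delta,
\end{equation}
or that the $\beta_j$ are nonzero and
\begin{equation}\label{hyp2}
\Bigl|\E_{u\in\F_p}\E_z\prod_{j=0}^ng_j(z+\alpha_jue')\prod_{j=1}^nf_j(z+\beta_ju^{-1}e)\Bigr|\geq\delta.
\end{equation}
Then $\|f_j\|_{U^s(e)}\geq c$ for all $j\in[n]$.
\end{thm}

The order $s$ is allowed to depend on $\delta$, which will do no harm. The proof rests on a lemma that assumes no algebraic structure in the shifts.

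\begin{lem}\label{words}
For all $n\in\N_+$ and $0<\delta\leq1$ there are $L\in\N_+$ and $c>0$ as follows. Let $Y$ be a finite set, and let $a_j\colon Y\to V$ and $f_j\colon V\to[-1,1]$ satisfy
$$\E_{y\in Y}\Bigl|\E_z\prod_{j=1}^nf_j(z+a_j(y))\Bigr|\geq2\delta.$$
Then there is a non-empty set $W\subseteq[n]^L$ of words, all rearrangements of one another, such that
$$\E_{y_1,\dots,y_L\in Y}\Bigl|\E_z\prod_{w\in W}f_1\Bigl(z+\sum_{l=1}^La_{w_l}(y_l)\Bigr)\Bigr|\geq c.$$
\end{lem}

\begin{proof}
We will choose $\rho>0$ small and then $m$ large, both in terms of $n,\delta$. Put $L=nm+1$. For a proportion at least $\delta^L$ of the tuples $(y_1,\dots,y_L)$, there are signs $\sigma_l$ with
\begin{equation}\label{signs}
\sigma_l\,\E_z\prod_jf_j(z+a_j(y_l))\geq\delta\qquad\text{for all }l\in[L].
\end{equation}
By the pigeonhole principle it suffices to find a suitable $W$ for each such tuple. Fix one, and put $a_w=\sum_la_{w_l}(y_l)$.

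Let $S_j$ be the set of words in which $j$ occurs $m+1$ times and every other letter occurs $m$ times. These sets are disjoint and have the same size $N$. For $w\in S_j$ put $F_z(w)=f_j(z+a_w)$. If $w\in S_1$ and $w_l=1$, let $w^{l,j}\in S_j$ be the result of changing the $l$-th letter to $j$. For a function $\Phi$ on $S_2\cup\dots\cup S_n$, define
$$T\Phi(w)=\frac1{m+1}\sum_{l\colon w_l=1}\sigma_l\prod_{j=2}^n\Phi(w^{l,j})\qquad(w\in S_1).$$
Since $a_{w^{l,j}}=a_w-a_1(y_l)+a_j(y_l)$, a translation of $z$ in \eqref{signs} gives
\begin{equation}\label{corr}
\E_zF_z(w)\,TF_z(w)\geq\delta\qquad\text{for all }w\in S_1.
\end{equation}

We approximate $TF_z$ within a small family that does not depend on $z$. Call $\Phi$ \emph{sparse} if it takes values in $\{0,\pm1/\rho\}$ and is nonzero at no more than $3\rho nN$ words. Let $\mathcal B$ consist of the functions $T\Phi$ with $\Phi$ sparse, truncated to $[-1,1]$. The usual bound for binomial sums gives
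$$|\mathcal B|\leq(2/\rho)^{3\rho nN}\leq\exp(\delta^2N/32)$$
if $\rho$ is small enough, whatever the value of $m$.

Given $z$, choose the values of $\Phi$ independently at random. Let $\Phi(w)$ equal $\rho^{-1}\operatorname{sgn}F_z(w)$ with probability $\rho|F_z(w)|$, and $0$ otherwise. For fixed $w\in S_1$ the words $w^{l,j}$ with $j\geq2$ are distinct. So $T\Phi(w)$ has mean $TF_z(w)$ and variance at most $\rho^{1-n}/m$. By Markov's inequality, some sparse $\Phi$ satisfies
$$\E_{w\in S_1}|T\Phi(w)-TF_z(w)|^2\leq3\rho^{1-n}/m\leq\delta^2/4$$
if $m$ is large enough. Truncation does not increase this error, as $|TF_z|\leq1$. By \eqref{corr} we obtain $b_z\in\mathcal B$ with
$$\E_z\sum_{w\in S_1}b_z(w)F_z(w)\geq\delta N/2.$$

We have $1+x\geq\exp(x-x^2)$ for $|x|\leq1/2$. Together with Jensen's inequality, this gives
$$\sum_{b\in\mathcal B}\E_z\prod_{w\in S_1}\Bigl(1+\frac\delta4b(w)F_z(w)\Bigr)\geq\exp\Bigl(\frac{\delta^2N}8-\frac{\delta^2N}{16}\Bigr).$$
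Hence one summand is at least $\exp(\delta^2N/32)\geq1+\delta^2/32$. Expanding its product, we find a non-empty $W\subseteq S_1$ with $|\E_z\prod_{w\in W}F_z(w)|\geq2^{-N}\delta^2/32$.
\end{proof}

\begin{lem}\label{homog}
Let $R_1,\dots,R_n$ be distinct rational functions of $h=(h_1,\dots,h_K)$ and $v$. Assume that each is a sum of at most $K$ terms $\beta/(v+\ell(h))$, with $\beta\in\F_p$ and $\ell$ a linear form. Let $b_j\colon\F_p^K\to V$ and $f_j\colon V\to[-1,1]$ be arbitrary. If
$$\E_{h,v}\Bigl|\E_z\prod_{j=1}^nf_j\bigl(z+b_j(h)+R_j(h,v)e\bigr)\Bigr|\geq\delta$$
and $p$ is large in terms of $n,K,\delta$, then $\|f_1\|_{U^s(e)}\gg_{n,K,\delta}1$ for some $s=O_{n,K,\delta}(1)$.
\end{lem}

\begin{proof}
All constants may depend on $n,K,\delta$. For a proportion at least $\delta/2$ of the $h$, the average over $v$ is at least $\delta/2$. For each such $h$, apply Lemma \ref{words} to the functions $f_j(\cdot+b_j(h))$. Only the shift $b_1(h)$ appears in the conclusion, and we absorb it into $z$. By the pigeonhole principle, a single $W$ satisfies
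$$\E_{h,v_1,\dots,v_L}\Bigl|\E_z\prod_{w\in W}f_1(z+R_we)\Bigr|\gg1,\qquad R_w=\sum_{l=1}^LR_{w_l}(h,v_l).$$

For $i\neq j$, the function $R_i-R_j$ is nonzero and vanishes at $v=\infty$, so it depends on $v$. Thus the $R_w$ are distinct rational functions of bounded degree. Their values are distinct outside a proportion $O(1/p)$ of the tuples $(h,v_1,\dots,v_L)$. Dividing a tuple by $\lambda\neq0$ multiplies every $R_w$ by $\lambda$. Averaging over $\lambda$ and then fixing a tuple, we find distinct $t_w\in\F_p$ with
$$\E_\lambda\Bigl|\E_z\prod_{w\in W}f_1(z+\lambda t_we)\Bigr|\gg1.$$
Now apply \eqref{gvn}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{control}]
By symmetry it suffices to treat $f_1$. Assume \eqref{hyp1}, and absorb $c_j$ into $f_j$. Apply Lemma \ref{words}, and write the $L$ independent values of $u$ as $v+h_1,\dots,v+h_L$. The shift attached to $w\in W$ is
$$v\Bigl(\sum_l\alpha_{w_l}\Bigr)e'+\Bigl(\sum_l\alpha_{w_l}h_l\Bigr)e'+\Bigl(\sum_l\frac{\beta_{w_l}}{v+h_l}\Bigr)e.$$
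The words of $W$ are rearrangements of one another, so the first term does not depend on $w$ and can be absorbed into $z$. The second term does not depend on $v$. The rational functions in the third term are distinct, because the $\beta_j$ are. So Lemma \ref{homog} applies, with every function equal to $f_1$.

Now assume \eqref{hyp2}. Replace $u$ by $u+\sum_{i=0}^na_i$ and $z$ by $z-\sum_{i=0}^n\alpha_ia_ie'$, and average over $a_i\in\F_p$. The factor containing $g_i$ does not depend on $a_i$. By \eqref{box} and H\"older's inequality,
$$\delta^{2^{n+1}}\leq\E_{h,v}\E_z\prod_{\omega\in\{0,1\}^{n+1}}\prod_{j=1}^nf_j\Bigl(z-\sum_i\omega_i\alpha_ih_ie'+\frac{\beta_j}{v+\omega\cdot h}e\Bigr).$$
The functions $\beta_j/(v+\omega\cdot h)$ are distinct, so Lemma \ref{homog} applies again.
\end{proof}

We return to the setting of Section \ref{s:conv}. A limit function $f$ is \emph{negligible} if there is a sequence $e=(e_p)$ of null vectors such that $\|f\|_{U^s(e)}=0$ for every $s$.

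\begin{coro}\label{negl}
In the regular case, if one of the limit functions $f_1,\dots,f_n$ is negligible, then
$$\lim_p\E_{U\in O(M)}\Bigl|\E_z\prod_jf_j(z+Ux_j)\Bigr|=0.$$
\end{coro}

\begin{proof}
Let $e$ be the null vector in question, with partner $e'$. For $u\neq0$, let $D_u\in O(M)$ send $e'$ to $ue'$ and $e$ to $u^{-1}e$, and fix $\{e,e'\}^\perp$ pointwise. Replace $U$ by $D_uU$ and average over $u$. For fixed $U$ this gives, up to $O(1/p)$, an average of the form \eqref{hyp1} with $\alpha_j=\langle Ux_j,e\rangle$ and $\beta_j=\langle Ux_j,e'\rangle$. By Theorem \ref{control}, we need only check that the $\beta_j$ are distinct for all but a proportion $O(1/p)$ of the $U$.

If $d=2$, then $\alpha_j\beta_j=M(x_j)$ is a nonzero constant, so $\beta_j$ determines $Ux_j$. If $d\geq3$, then by Witt's theorem $U^{-1}e'$ is uniformly distributed among the $\gg p^{d-1}$ null vectors. The form $M$ does not vanish identically on the hyperplane $(x_i-x_j)^\perp$, which therefore contains $O(p^{d-2})$ of them.
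\end{proof}

\section{Laurent sequences in nilmanifolds}\label{s:laurent}

We work with the adelic nilmanifolds $[G]=G(\A)/G(\Q)$ of Appendix \ref{app1}, because every rational automorphism of $G$ acts on them. We identify $G(\Q_p)$ with the group of adeles that are trivial away from $p$.

\subsection{A factorization lemma}
Let $\bO\subseteq\bL$ be the ultraproducts of the rings $\Z_p\subseteq\Q_p$. Both contain $\Q$. Let $y=(y_1,\dots,y_D)$.

\begin{defn}
A \emph{Laurent sequence} in $G$ is an element $\psi\in G(\bL[y,u^{\pm1}])$. It is represented by maps $\psi_p\colon\Z_p^D\times\Z_p^\times\to G(\Q_p)$ whose logarithms are Laurent polynomials of bounded degree. Let $\mu_\psi$ be the weak limit of the distributions of $\psi_p(y,u)G(\Q)$ in $[G]$, where $(y,u)$ has Haar distribution. We call $\psi$
\begin{itemize}
\item \emph{integral} if $\psi\in G(\bO[y,u^{\pm1}])$;
\item \emph{generic} in $G$ if $\eta\circ\psi\notin\bL+\bO[y,u^{\pm1}]$ for every nontrivial horizontal character $\eta$ of $G$.
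\end{itemize}
A constant $q\in G(\bL)$ is \emph{bounded} if it is represented by elements $q_p\in G(\Q)$ for which the adeles $\hat q_p$ lie in a compact set. Here $\hat q_p$ equals $1$ at $p$ and $q_p$ at all other places.
\end{defn}

Suppose that $\psi=\gamma\psi'q$, with $\gamma$ integral and $q$ bounded. Then $\psi_pG(\Q)=\gamma_p\hat q_p^{-1}\psi'_pG(\Q)$, and $\gamma_p\to1$ uniformly in $G(\A)$. So with $\kappa=\lim_p\hat q_p^{-1}$, every continuous $F$ on $[G]$ satisfies
\begin{equation}\label{shift}
\lim_p\sup|F(\psi_p)-F(\kappa\psi'_p)|=0,\qquad\text{and thus}\qquad\mu_\psi=\kappa\mu_{\psi'}.
\end{equation}

If the Lie algebra has a grading $\g=\bigoplus_{i\in\Z}\g_i$, we call $\psi$ \emph{homogeneous} when, for each $i$, the coefficient of $u^i$ in $\log\psi$ lies in $\g_i\otimes\bL[y]$. The homogeneous sequences form a group.

\begin{lem}\label{factor}
Every Laurent sequence in $G$ can be written as $\gamma\psi'q$, where $\gamma$ is integral, $q$ is bounded, and $\psi'$ is a generic Laurent sequence in a subgroup $H\leq G$. For a homogeneous sequence, we may take $H$ graded and $\psi'$ homogeneous.
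\end{lem}

\begin{proof}
If $\psi$ is not generic, then $\eta\circ\psi=c+P$ for some $\eta\neq0$, $c\in\bL$ and $P\in\bO[y,u^{\pm1}]$. We may take $c_p\in\Z[1/p]\cap[0,1)$. Choose $Y\in\g$ with $\eta(Y)=1$. Then $\exp(PY)$ is integral, $\exp(cY)$ is bounded, and $\exp(-PY)\,\psi\exp(-cY)$ lies in $\ker\eta$. Now induct on $\dim G$.

In the homogeneous case, replace $\eta$ by a nonzero graded component, say of degree $i$, and take $Y\in\g_i$. If $i\neq0$ we can take $c=0$. All three factors are then homogeneous.
\end{proof}

\subsection{The equidistribution theorem}

\begin{thm}\label{equi}
If $\psi$ is generic in $G$, then $\mu_\psi=m_G$.
\end{thm}

We begin with the polynomial case.

\begin{lem}\label{polycase}
Theorem \ref{equi} holds if $\psi$ involves no negative power of $u$.
\end{lem}

\begin{proof}
Letting $u$ range over $\Z_p$ does not change $\mu_\psi$. Suppose that $\mu_\psi$ and $m_G$ disagree on a continuous function on some $G(\R)/\Gamma$. Choose a lattice $\Lambda\subseteq\g$ with $\exp(\Lambda\otimes\Z_\ell)\subseteq\Gamma_\ell$ for all primes $\ell$. Approximate the coefficients of $\log\psi_p$ by elements of $\Lambda\otimes\Z[1/p]$, closely enough that the resulting map $g_p$ has $\psi_pg_p^{-1}\in\Gamma_p$ throughout $\Z_p^{D+1}$.

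By (N3), at integer points $\psi_pG(\Q)$ projects to $g_p^{-1}\Gamma$. This projection is locally constant on $\Z_p^{D+1}$. So its distribution is that of $g_p^{-1}\Gamma$ on $[p^a]^{D+1}$, for every large $a$. Theorem \ref{GT} now gives a fixed $\eta\neq0$ such that $\eta\circ g_p$ is constant modulo $\Z$ for most $p$. Once $p$ exceeds the degree, the non-constant coefficients of $\eta\circ g_p$ lie in $\Z_p$, and so do those of $\eta\circ\psi_p$. This contradicts genericity.
\end{proof}

Now let $\g$ be graded. For $w\in\Q^\times$, let $\theta_w$ be the automorphism which multiplies $\g_i$ by $w^i$. Fix $K\geq 1$ such that $\g_i=0$ for $|i|\geq K$, and let $I=\{0,1\}^K$. For $a=(a^0,a^1)\in\N_+^{2K}$, $\omega\in I$ and a continuous $F$ on $[G]$, put
$$w_\omega=a_1^{\omega_1}+\dots+a_K^{\omega_K},\qquad F_a=\prod_{\omega\in I}\mathcal C^{|\omega|}F\circ\theta_{w_\omega}.$$
For each $i<0$, the functions $a\mapsto w_\omega^i$ are linearly independent, since their poles lie on different hyperplanes. Let $J$ be the normal subgroup generated by the $\g_i$ with $i<0$. Let $F^J$ be the average of $F$ over the fibers of $[G]\to[G/J]$.

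\begin{lem}\label{cubes}
If $F^J=0$, then $\E_{a\in[T]^{2K}}\int F_a\,dm_G\to0$ as $T\to\infty$.
\end{lem}

\begin{proof}
Define $\iota_a\colon G\to G^I$ by $\iota_a(x)=(\theta_{w_\omega}x)_{\omega}$. Let $H\leq G^I$ be generated by the images of all the $\iota_a$. By the linear independence just noted, its Lie algebra $\h$ contains $\g_i^I$ for $i<0$. Each coordinate projection maps $\h$ onto $\g$, so $\h$ meets each factor in an ideal. Hence $J^I\leq H$, and $\prod_\omega\mathcal C^{|\omega|}F(x_\omega)$ has integral zero over $[H]$.

It remains to show that the measures $\E_{a\in[T]^{2K}}(\iota_a)_*m_G$ converge to $m_H$. Take a basis $Y_1,\dots,Y_m$ of $\g$, and set
$$g(a,t)=\exp\Bigl(\sqrt2\,\Bigl(\prod_{\omega}w_\omega^K\Bigr)\sum_{l=1}^mt_l\,\iota_a(Y_l)\Bigr)\in H(\R).$$
This is a polynomial sequence in $(a,t)\in\Z^{2K+m}$. A nontrivial horizontal character of $H$ sends it to $\sqrt2$ times a non-constant rational polynomial. By Theorem \ref{Leib} and (N2), it is equidistributed in $[H]$ along all boxes whose sides tend to infinity. For fixed $a$, the same argument shows that $t\mapsto g(a,t)$ has limiting distribution $(\iota_a)_*m_G$. Now use the boxes $[T]^{2K}\times[T']^m$, with $T'$ growing fast enough.
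\end{proof}

\begin{proof}[Proof of Theorem \ref{equi}]
Suppose first that $\psi$ is homogeneous, and induct on $\dim G$. There is nothing to prove when $G$ is trivial. Write $\mu=\mu_\psi$. Since $\theta_w\psi(y,u)=\psi(y,wu)$ and $w\in\Z_p^\times$ for large $p$, the measure $\mu$ is invariant under every $\theta_w$. Take $w=a_1+\dots+a_K$ and average over $a_i\in[T]$. By \eqref{box} and H\"older's inequality,
\begin{equation}\label{vdc}
\Bigl|\int F\,d\mu\Bigr|^{2^K}\leq\E_{a\in[T]^{2K}}\int F_a\,d\mu
\end{equation}
for every continuous $F$ and every $T$.

The center $Z$ of $G$ is graded and nontrivial. By induction, $\mu$ and $m_G$ agree on functions which factor through $[G/Z]$. It suffices to compare them on a function $F$ with a central frequency $\xi$. Write $\xi=\sum_i\xi_i$ according to the grading. Then $F_a$ has central frequency
$$\sum_i\Bigl(\sum_{\omega\in I}(-1)^{|\omega|}w_\omega^i\Bigr)\xi_i.$$
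The coefficient of $\xi_i$ vanishes for $0\leq i<K$. For $i<0$ it is a nonzero rational function of $a$.

\emph{Case 1: $\xi_i=0$ for all $i<0$.} The image of $\psi$ in $G/J$ is generic and has no negative powers of $u$. So $\int F^J\,d\mu=\int F\,dm_G$ by Lemma \ref{polycase}. The function $F'=F-F^J$ also has central frequency $\xi$. Hence $F'_a$ factors through $[G/Z]$, and $\int F'_a\,d\mu=\int F'_a\,dm_G$. By \eqref{vdc} and Lemma \ref{cubes}, $\int F'\,d\mu=0$. Thus $\int F\,d\mu=\int F\,dm_G$.

Replacing $u$ by $1/u$ and reversing the grading, we get the same conclusion when $\xi_i=0$ for all $i>0$.

\emph{Case 2: $\xi_i\neq0$ for some $i<0$.} The frequency of $F_a$ has no component of positive degree, so $\int F_a\,d\mu=\int F_a\,dm_G$ by the previous sentence. This frequency is nonzero for all but a proportion $O(1/T)$ of the $a\in[T]^{2K}$, and then the integral vanishes. So \eqref{vdc} gives $\int F\,d\mu=0=\int F\,dm_G$.

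Now let $\psi$ be any generic sequence. Let $\tilde\g\subseteq\g\otimes\Q[\tau^{\pm1}]$ be generated by the spaces $\g\tau^i$ for which $u^i$ occurs in $\log\psi$. This is a finite-dimensional graded nilpotent Lie algebra, and $\psi(y,u\tau)$ is a homogeneous sequence in its group. Factor this sequence by Lemma \ref{factor}, apply the homogeneous case, and set $\tau=1$. We obtain $\psi=\gamma\psi'q$, where $\psi'$ lies in a subgroup $H\leq G$ and $\mu_{\psi'}=m_H$. Every proper subgroup is annihilated by a nontrivial horizontal character, so genericity forces $H=G$. Finally, apply \eqref{shift}.
\end{proof}

\subsection{A structure theorem}

\begin{defn}
A limit function $f$ is a \emph{nilsequence} if there are a group $G$, a polynomial $\phi\in G(\bL[z_1,\dots,z_d])$ and a continuous $F\colon[G]\to\R$ such that
$$\lim_p\sup_{z\in\Z_p^d}|f_p(z\bmod p)-F(\phi_p(z))|=0.$$
We then write $f=F(\phi)$.
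\end{defn}

Nilsequences form an algebra, closed under composition with continuous functions and under affine changes of variable. By Lemma \ref{factor} and \eqref{shift}, we may always take $\phi$ generic.

\begin{lem}\label{periodic}
A limit function whose terms are $p$-periodic nilsequences of bounded complexity (see Appendix \ref{app3}) is a nilsequence.
\end{lem}

\begin{proof}
For most $p$ we have $f_p(z)=F_p(g_p(z)\Gamma)$ on one nilmanifold $G(\R)/\Gamma$. Multiply $g_p$ on the left by a bounded element and on the right by an element of $\Gamma$, and translate $F_p$ accordingly, so that $g_p(0)=1$. By the Arzel\`a--Ascoli theorem, $F=\lim_pF_p$ is a uniform limit.

In a Mal'cev basis for $\Gamma$ adapted to the lower central series, write $g_p(z)=\prod_i\exp(P_i(z)Y_i)$. We claim that $P_j(\Z^d)\subseteq\Z[1/p]$ for all $j$. Assume this for $i<j$, and let $g'$ be the product of the first $j-1$ factors. It has rational coefficients, and its values lie in $\Gamma_\ell$ for all $\ell\neq p$. By $p$-adic continuity, $g'\Gamma$ is $p^a$-periodic for some $a\geq1$. Since $Y_j$ is central modulo the later basis vectors, $P_j$ is $p^a$-periodic modulo $\Z$.

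Fix $z$, and let $\partial$ be the difference operator in one variable. The sequence $l\mapsto P_j(lz)\bmod\Z$ is annihilated by a power of $\partial$, and by $(1+\partial)^{p^a}-1=p^a\partial+\partial^2(\cdots)$. It is therefore annihilated by $p^b\partial$ for some $b$. As $P_j(0)=0$, the claim follows.

By (N3), we may now take $\phi_p=g_p^{-1}$, read $p$-adically.
\end{proof}

\begin{coro}\label{indep}
If $A$ and $B$ are nilsequences in one variable, then
$$\lim_p\E_{u\in\F_p}A(u)B(1/u)=\int A\int B.$$
\end{coro}

\begin{proof}
Write $A=F_1(\phi_1)$ and $B=F_2(\phi_2)$, with $\phi_i$ generic in $G_i$. Positive and negative powers of $u$ cannot cancel, so $(\phi_1(u),\phi_2(1/u))$ is generic in $G_1\times G_2$. Apply Theorem \ref{equi}.
\end{proof}

\begin{thm}[Structure theorem]\label{structure}
There is a limit function $f$ with $0\leq f\leq1$ and $\int f\geq\e$ such that $f$ is an $L^1$-limit of nilsequences and $\one_E-f$ is a sum of $d$ negligible functions.
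\end{thm}

\begin{proof}
Choose a basis $e_1,\dots,e_d$ of null vectors. A \emph{dual function} of order $s$ along $e$ has the form
$$z\mapsto\E_{h\in(\F_pe)^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}f_\omega(z+\omega\cdot h),\qquad|f_\omega|\leq1.$$
The product of dual functions of orders $s$ and $s'$ is a dual function of order $s+s'$, in which the unused entries equal $1$.

Let $\mathcal A_i$ consist of the limit functions $f$ for which there are $C,s$ such that, for each $j\leq i$ and most $p$, the function $f_p/C$ is a convex combination of dual functions of order $s$ along $e_j$. These are algebras, and $\mathcal A_0$ contains all limit functions. They generate $\sigma$-algebras $\mathcal Z_0\supseteq\dots\supseteq\mathcal Z_d$. Put $f=\E(\one_E|\mathcal Z_d)$.

Consider $g=\E(\one_E|\mathcal Z_{i-1})-\E(\one_E|\mathcal Z_i)$. A dual function along $e_i$ with entries in $\mathcal A_{i-1}$ belongs to $\mathcal A_i$. By the Weierstrass approximation theorem, $g$ is an $L^1$-limit of uniformly bounded elements of $\mathcal A_{i-1}$. So the dual function $\mathcal Dg$ of order $s$ along $e_i$, with all entries equal to $g$, is $\mathcal Z_i$-measurable. Therefore $\|g\|_{U^s(e_i)}^{2^s}=\int g\,\mathcal Dg=0$, and $g$ is negligible.

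It remains to show that every $b\in\mathcal A_d$ is measurable for the $\sigma$-algebra $\mathcal N$ generated by nilsequences. By the Gowers--Cauchy--Schwarz inequality, $|\E\,b_pg'|\leq C\|g'\|_{U^s(e_j)}$ for all $j$ and all $g'$. Applying Theorem \ref{concat} $d-1$ times, we see that $b$ is orthogonal to every limit function whose $U^{s'}(V)$ norms all vanish. By Theorem \ref{inverse} and Lemma \ref{periodic}, $b-\E(b|\mathcal N)$ is such a function. Hence it is zero.
\end{proof}

\section{Equidistribution on product spaces}\label{s:joint}

\subsection{Parametrizing the rotations}
Let $\bF$ be the ultraproduct of the fields $\F_p$. It has characteristic zero and is the residue field of $\bO$. We view $M$ and the $x_j$ as defined over $\bF$.

\begin{lem}\label{param}
There is a matrix $U(t,u)\in SO(M)$ with entries in $\bF[t,u^{\pm1}]$, where $t=(t_1,\dots,t_D)$, whose image is Zariski dense in $SO(M)$. Moreover, for all $\varphi_p\colon O(M_p)\to[0,1]$,
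$$\lim_p\E_{t\in\F_p^D,\,u\in\F_p^\times}\varphi_p(U(t,u))\ll_d\lim_p\E_{U\in O(M_p)}\varphi_p(U).$$
\end{lem}

\begin{proof}
Let $e$ be null with partner $e'$. For $d=2$, take the map $D_u$ from Corollary \ref{negl}. It runs once through $SO(M)$.

Let $d\geq3$. The Lie algebra $\mathfrak{so}(M)$ is spanned by the maps $v\wedge v'\colon x\mapsto\langle x,v\rangle v'-\langle x,v'\rangle v$. Such a map is nilpotent if $M(v)=\langle v,v'\rangle=0$. For $w,w'\perp e,e'$, this applies to
$$e\wedge w,\qquad e'\wedge w,\qquad(e+w-M(w)e')\wedge(w'-\langle w,w'\rangle e').$$
Modulo maps of the first two kinds, the third equals $w\wedge w'-\langle w,w'\rangle e\wedge e'$. Taking $w=w'$ with $M(w)\neq0$ gives $e\wedge e'$, so these maps span $\mathfrak{so}(M)$.

Choose a basis $Y_1,\dots,Y_D$ among them, where $D=\binom d2$, and put $U(t,u)=\prod_i\exp(t_iY_i)$. The differential in $t$ is bijective at $t=0$, so the image is dense. The differential is injective outside a proportion $O_d(1/p)$ of the $t\in\F_p^D$. By B\'ezout's theorem, each matrix has $O_d(1)$ preimages where it is injective. Since $|O(M_p)|\leq3p^D$, the inequality follows.
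\end{proof}

Let $\Bbbk\subseteq\bF$ be the field generated by the coefficients of $M$ and $U$ and the coordinates of the $x_j$. It has an embedding in $\bO$ which is a section of the reduction map. Indeed, lift a transcendence basis arbitrarily; nonzero rational polynomials in the lifts are units. Then lift a primitive element by Hensel's lemma. From now on we regard $\Bbbk$ as a subfield of $\bO$. The identities $M(x_1)=\dots=M(x_n)$ then hold exactly in $\bO$.

\subsection{The joint orbit contains the diagonal}
For $\phi\in G(\bL[z])$, define a Laurent sequence in $G^n$ by
$$\phi^X(z,t,u)=\bigl(\phi(z+U(t,u)x_j)\bigr)_{j\in[n]}.$$

\begin{thm}[Joint equidistribution]\label{joint}
If $\phi$ is generic in $G$, then $\mu_{\phi^X}=m_H$ for a subgroup $H\leq G^n$ which contains the diagonal.
\end{thm}

We need two lemmas. The first is where the common sphere is used.

\begin{lem}\label{sphere}
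If $P_1,\dots,P_n\in\bL[z]$ satisfy $\sum_jP_j(z+U(t,u)x_j)=0$, then $\sum_jP_j=0$.
\end{lem}

\begin{proof}
By Zariski density, the identity holds for every $U$ in the algebraic group $SO(M)$. This group is reductive and $\bL$ has characteristic zero. So there is a normalized invariant integral $\int dU$ on its regular functions, the Reynolds operator. The polynomial $\int P(z+Ux)\,dU$ is invariant under $SO(M)$ acting on $x$. As $d\geq2$, it is a polynomial in $z$ and $M(x)$. Hence $\mathcal SP=\int P(z+Ux_j)\,dU$ does not depend on $j$, and $\mathcal S(\sum_jP_j)=0$. But $\mathcal S$ preserves the terms of top degree, so it is injective.
\end{proof}

\begin{lem}\label{integral}
Let $\fu$ be a nilpotent Lie algebra over $\Bbbk$, of any dimension, with subalgebras $\mathfrak a$ and $\mathfrak b$. Let $a\in\exp(\mathfrak a\otimes\bL)$ and $b\in\exp(\mathfrak b\otimes\bL)$ satisfy $ab^{-1}\in\exp(\fu\otimes\bO)$. Then there is $a_0\in\exp(\mathfrak a\otimes\bO)$ with $a_0^{-1}a\in\exp(\mathfrak b\otimes\bL)$.
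\end{lem}

\begin{proof}
Let $\fu=\fu_1\supseteq\fu_2\supseteq\cdots$ be the lower central series, and put
$$\mathfrak c_i=\{(Y,Y')\in\mathfrak a\times\mathfrak b\colon Y-Y'\in\fu_i\}.$$
The map $\lambda_i(Y,Y')=Y-Y'$ is a Lie homomorphism $\mathfrak c_i\to\fu_i/\fu_{i+1}$ with kernel $\mathfrak c_{i+1}$.

Suppose that $(a,b)\in\exp(\mathfrak c_i\otimes\bL)$, as is the case for $i=1$. Its image under $\lambda_i$ is $\log(ab^{-1})$ modulo $\fu_{i+1}$, which has coefficients in $\bO$. A $\Bbbk$-linear section of $\lambda_i$ over its image gives $(a',b')\in\exp(\mathfrak c_i\otimes\bO)$ with the same image. The pair $(a'^{-1}a,b'^{-1}b)$ still satisfies the hypothesis, and it lies in $\exp(\mathfrak c_{i+1}\otimes\bL)$. After finitely many steps its two entries are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{joint}]
Write $\phi^X=\gamma\psi q$ as in Lemma \ref{factor}, with $\psi$ generic in $H_0\leq G^n$ and $q=(q_1,\dots,q_n)$. By Theorem \ref{equi} and \eqref{shift}, $\mu_{\phi^X}=\kappa m_{H_0}$, where $\kappa$ depends only on $q$. Apply Lemma \ref{integral} to $a=\phi^Xq^{-1}$ and $b=\psi$, with
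\begin{gather*}
\fu=\g^n\otimes\Bbbk[z,t,u^{\pm1}],\qquad\mathfrak b=\h_0\otimes\Bbbk[z,t,u^{\pm1}],\\
\mathfrak a=\bigl\{\bigl(P_j(z+U(t,u)x_j)\bigr)_j\colon P_j\in\g\otimes\Bbbk[z]\bigr\}.
\end{gather*}
We get $\gamma_j\in G(\bO[z])$ such that the polynomials $\phi_j=\gamma_j^{-1}\phi q_j^{-1}$ satisfy
$$\bigl(\log\phi_j(z+U(t,u)x_j)\bigr)_j\in\h_0\otimes\bL[z,t,u^{\pm1}].$$
Compose with any linear functional vanishing on $\h_0$, and apply Lemma \ref{sphere}. It follows that $(\phi_1,\dots,\phi_n)\in H_0(\bL[z])$.

Now $(\phi,\dots,\phi)=(\gamma_j)_j(\phi_j)_j\,q$. By \eqref{shift}, the limit measure of this sequence is supported in $\kappa[H_0]$. By Theorem \ref{equi}, its support is the whole diagonal of $[G]^n$.

In particular, $\kappa[H_0]$ contains the identity coset. So $\kappa H_0(\A)$ contains some $g_0\in G^n(\Q)$, and $\kappa m_{H_0}=m_H$ with $H=g_0H_0g_0^{-1}$. Any diagonal element of $G^n(\R)$ can now be written as $hg$ with $h\in H(\A)$ and $g\in G^n(\Q)$. Its components at the finite places are trivial, which forces $g\in H(\Q)$. Thus $H$ contains the diagonal.
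\end{proof}

\section{Proof of Theorem \ref{main2}}\label{s:proof}

We show that the limit of the left side of \eqref{count} is positive, contrary to the assumptions of Section \ref{s:conv}.

\subsection{The regular case}
For a limit function $g$, put
$$\Lambda(g)=\lim_p\E_{z,t,u}\prod_{j=1}^ng(z+U(t,u)x_j).$$
By Lemma \ref{param}, it suffices to prove that $\Lambda(\one_E)>0$. Let $f$ be given by Theorem \ref{structure}. By Corollary \ref{negl} and Lemma \ref{param}, $\Lambda(\one_E)=\Lambda(f)$.

Choose $0<\eta<\e$ with $(\e-\eta)^n>2n\eta$. Fix a nilsequence $f_1=F_1(\phi_1)$ with $0\leq F_1\leq1$, $\|f-f_1\|_1\leq\eta$ and $\phi_1$ generic in $G_1$. Let $H_1\leq G_1^n$ be given by Theorem \ref{joint}. Take a compact neighborhood $\Omega$ of the identity in $H_1(\A)$ such that $|F_1(h_jx)-F_1(x)|\leq\eta$ for all $h\in\Omega$, $x\in[G_1]$ and $j\in[n]$.

Let $\nu$ be the distribution of $(h_1x,\dots,h_nx)$, where $h\in\Omega$ and $x\in[G_1]$ are independent and Haar distributed. Every marginal of $\nu$ is $m_{G_1}$, and
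\begin{equation}\label{near}
\int F_1^{\otimes n}\,d\nu\geq\int F_1^n\,dm_{G_1}-n\eta\geq(\e-\eta)^n-n\eta.
\end{equation}
The point $(x,\dots,x)$ lies in $[H_1]$, and $H_1(\Q)$ is discrete and cocompact in $H_1(\A)$. Hence $\nu=\varpi\,m_{H_1}$ for a function $\varpi$ bounded by some constant $C$.

We now show that the same weight works for every finer approximation of $f$. Let $f_2=F_2(\phi_2)$ be any nilsequence with $0\leq F_2\leq1$. Write $(\phi_1,\phi_2)=\gamma\phi q$, with $\phi$ generic in some $G\leq G_1\times G_2$. Let $H\leq G^n$ be given by Theorem \ref{joint} for $\phi$. Let $\pi\colon G\to G_1$ be the projection, let $\kappa=(\kappa_1,\kappa_2)$ be as in \eqref{shift}, and put $\Pi(x)=\kappa_1\pi(x)$. By \eqref{shift}:
\begin{itemize}
\item $f_1=(F_1\circ\Pi)(\phi)$, and $f_2=F(\phi)$ for a continuous $F\colon[G]\to[0,1]$;
\item $\Pi$ sends $m_G$ to $m_{G_1}$, so $\pi$ is onto;
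\item $\Pi^{\times n}$ sends $m_H$ to $m_{H_1}$.
\end{itemize}

The measure $\tilde\nu=(\varpi\circ\Pi^{\times n})\,m_H$ projects to $\nu$. Since $H$ contains the diagonal, $\tilde\nu$ is invariant under the diagonal action of $(\ker\pi)(\A)$. So each marginal of $\tilde\nu$ is invariant under $(\ker\pi)(\A)$ and projects to $m_{G_1}$. By (N1), it equals $m_G$. Therefore
$$C\Lambda(f_2)=C\int F^{\otimes n}\,dm_H\geq\int F^{\otimes n}\,d\tilde\nu\geq\int F_1^{\otimes n}\,d\nu-n\|f_1-f_2\|_1.$$
The constant $C$ does not depend on $f_2$. Letting $f_2\to f$ in $L^1$ and using \eqref{near}, we conclude that
$$C\Lambda(f)\geq(\e-\eta)^n-2n\eta>0.$$

\subsection{The singular case}
Here the $x_j$ lie on the two null lines $\F_pe'$ and $\F_pe$. After adding points, we may assume that the configuration consists of $0$, the $\alpha_je'$ and the $\beta_je$ for $j\in[n]$. The $\alpha_j$ are distinct and nonzero, and so are the $\beta_j$. For $f,f'\colon V\to[0,1]$, put
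$$A_z(u)=\prod_jf(z+\alpha_jue'),\qquad B_z(v)=\prod_jf'(z+\beta_jve),$$
and
\begin{align*}
\Lambda_1(f,f')&=\E_z\one_E(z)\,\E_uA_z(u)B_z(1/u),\\
\Lambda_2(f,f')&=\E_z\one_E(z)\,\E_uA_z(u)\,\E_vB_z(v).
\end{align*}
The maps $D_u$ form half of $O(M)$, so it suffices to prove that $\lim_p\Lambda_1(\one_E,\one_E)>0$.

Let $\eta>0$. By Theorem \ref{control} (with hypothesis \eqref{hyp2}) and \eqref{gvn}, there are $s,c$ with the following property for large $p$. Both forms change by $O_n(\eta)$ when $f'$ is changed by less than $c$ in $U^s(e)$, or $f$ by less than $c$ in $U^s(e')$. The same is true of changes by at most $\eta$ in $L^1$.

Apply Theorem \ref{regularity} to $\one_E$ on every line parallel to $e'$, and separately on every line parallel to $e$. This gives $f$ and $f'$ whose restrictions to the respective lines are $p$-periodic nilsequences of bounded complexity, and such that
$$\Lambda_i(f,f')=\Lambda_i(\one_E,\one_E)+O_n(\eta)\qquad(i=1,2).$$
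By Lemma \ref{periodic}, $A_z$ and $B_z$ are nilsequences for every sequence $z=(z_p)$. Choose $z_p$ to maximize $|\E_uA_z(u)B_z(1/u)-\E A_z\,\E B_z|$. Corollary \ref{indep} then shows that $\Lambda_1(f,f')$ and $\Lambda_2(f,f')$ have the same limit. Since $\eta$ is arbitrary,
$$\lim_p\Lambda_1(\one_E,\one_E)=\lim_p\Lambda_2(\one_E,\one_E).$$

By the Furstenberg--Katznelson theorem \cite{FK}, there is $T=T(n,\e)$ such that every subset of $[T]^{2n}$ of density at least $\e/2$ contains a \emph{corner}. This means a point together with its translates by $l$ times each standard basis vector, for some $1\leq l<T$. Choose $z,u,v$ uniformly at random, and consider the map
$$[T]^{2n}\to V,\qquad(a,b)\mapsto z+\sum_ja_j\alpha_jue'+\sum_jb_j\beta_jve.$$
With probability at least $\e/2$, the preimage of $E$ has density at least $\e/2$, and so contains a corner. When $p>T$, each of the at most $T^{2n+1}$ corners is mapped into $E$ with probability exactly $\Lambda_2(\one_E,\one_E)$. Hence $\Lambda_2(\one_E,\one_E)\geq\e/(2T^{2n+1})$. This proves Theorem \ref{main2}, and with it Theorem \ref{main}. \qed

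\appendix
\section{Background and quoted results}\label{app}

\subsection{Adelic nilmanifolds}\label{app1}
Each group $G$ in Sections \ref{s:laurent}--\ref{s:proof} is given by a finite-dimensional nilpotent Lie algebra $\g$ over $\Q$. For a commutative $\Q$-algebra $R$, the group $G(R)=\exp(\g\otimes R)$ is defined by the Baker--Campbell--Hausdorff formula. Subgroups and homomorphisms always come from rational Lie subalgebras and Lie homomorphisms. A \emph{horizontal character} is a Lie homomorphism $\g\to\Q$, which we also view as a homomorphism from $G$ to the additive group.

Let $\A$ be the ring of adeles of $\Q$. The space $[G]=G(\A)/G(\Q)$ is compact and has a unique invariant probability measure $m_G$. We use the following standard facts (see \cite{Moore,PR}).
\begin{itemize}
\item[(N1)] If $H\leq G$, then $[H]$ is a closed subset of $[G]$. If $H$ is normal, the fibers of $[G]\to[G/H]$ are the $H(\A)$-orbits, and an $H(\A)$-invariant measure is determined by its projection.
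\item[(N2)] Let $\Gamma\subseteq G(\Q)$ be a lattice in $G(\R)$, with closure $\Gamma_\ell$ in $G(\Q_\ell)$. Then $\overline\Gamma=\prod_\ell\Gamma_\ell$ is compact and open in the finite adeles of $G$, it meets $G(\Q)$ in $\Gamma$, and $\overline\Gamma\backslash[G]=G(\R)/\Gamma$. The space $[G]$ is the inverse limit of these nilmanifolds. By Mal'cev's theorem, every quotient of a connected, simply connected nilpotent Lie group by a lattice arises in this way.
\item[(N3)] Suppose that $g\in G(\Q)$ lies in $\Gamma_\ell$ for all $\ell\neq p$, and that $x\in\Gamma_pg\subseteq G(\Q_p)$. Then $xG(\Q)$ projects to $g^{-1}\Gamma$, as one sees by multiplying on the right by $g^{-1}$.
\end{itemize}

Let $Z$ be the center of $G$, and let $\chi$ be the standard character of $\A/\Q$. A continuous function $F$ on $[G]$ has \emph{central frequency} $\xi$, a horizontal character of $Z$, if $F(gx)=\chi(\xi(g))F(x)$ for all $g\in Z(\A)$. By Fourier analysis on the compact group $[Z]$, such functions span a uniformly dense subspace of the continuous functions.

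\subsection{Equidistribution of polynomial sequences}
A \emph{polynomial sequence} is a map $g\colon\Z^D\to G(\R)$ whose logarithm is a polynomial. Its degree is the degree of that polynomial. Fix a lattice $\Gamma$ as in (N2).

\begin{thm}[A special case of Green--Tao {\cite[Theorem 8.6 and erratum]{GT12}}]\label{GT}
Fix $D$, a bound for the degree, a continuous $F$ on $G(\R)/\Gamma$ and $\delta>0$. There is a finite set of nontrivial horizontal characters with the following property. If
$$\Bigl|\E_{y\in[T]^D}F(g(y)\Gamma)-\int F\Bigr|\geq\delta$$
for arbitrarily large $T$, then $\eta\circ g$ is constant modulo $\Z$ for some $\eta$ in this set.
\end{thm}

\begin{thm}[Leibman \cite{Lei}, with Weyl's theorem]\label{Leib}
Suppose that $\eta\circ g$ has an irrational non-constant coefficient for every nontrivial horizontal character $\eta$. Then $g\Gamma$ is equidistributed in $G(\R)/\Gamma$ along every F\o lner sequence in $\Z^D$.
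\end{thm}

\subsection{Inverse and concatenation theorems}\label{app3}
A \emph{$p$-periodic nilsequence} on $\F_p^d$ is a function $F(g(z)\Gamma)$, where $g$ is a polynomial sequence and $g\Gamma$ is $p\Z^d$-periodic. \emph{Bounded complexity} means that the nilmanifold comes from a fixed finite list, and that the degree of $g$ and the Lipschitz norm of $F$ are bounded.

\begin{thm}[Candela--Gonz\'alez-S\'anchez--Szegedy {\cite[Theorem 1.3]{CGS}}]\label{inverse}
If $f\colon\F_p^d\to[-1,1]$ has $\|f\|_{U^s(V)}\geq\delta$, then $|\E f\overline{f'}|\gg_{d,s,\delta}1$ for a $p$-periodic nilsequence $f'$ whose complexity is bounded in terms of $d,s,\delta$.
\end{thm}

See also \cite[Theorem 1.7 and Remark 1.11]{CSz}. The statement in \cite{CGS} uses polynomial maps $\F_p^d\to G(\R)/\Gamma$. Their pullbacks to $\Z^d$ lift to polynomial sequences in the usual way, by lifting Taylor coefficients one step of the filtration at a time.

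\begin{thm}[Candela--Sisask {\cite[Theorem 3.4]{CS}}]\label{regularity}
Let $s\geq2$ and $\eta>0$. For every $f\colon\F_p\to[0,1]$ there are $f',f''\colon\F_p\to[0,1]$ with $\|f-f''\|_{U^s}\leq\eta$ and $\|f''-f'\|_{L^2}\leq\eta$, such that $f'$ is a $p$-periodic nilsequence whose complexity is bounded in terms of $s,\eta$.
\end{thm}

For a subspace $H\leq V$, let $\|f\|^*_{H,s,\eta}$ be the supremum of $|\E f\overline g|$ over all $g$ with $|g|\leq1$ and $\|g\|_{U^s(H)}\leq\eta$.

\begin{thm}[Tao--Ziegler {\cite[Theorem 1.11]{TZ}}]\label{concat}
Suppose that $|f|\leq1$, and that $\|f\|^*_{H_i,s_i,\eta}\leq c_i(\eta)$ for $i=1,2$ and all $\eta>0$, where $c_i(\eta)\to0$ as $\eta\to0$. Then
$$\|f\|^*_{H_1+H_2,\,s_1+s_2-1,\,\eta}\leq c(\eta),$$
where the function $c$ depends only on $s_1,s_2,c_1,c_2$ and tends to $0$ with $\eta$.
\end{thm}

\begin{thebibliography}{99}
\bibitem{AK} J. Ax and S. Kochen, \emph{Diophantine problems over local fields I}, Amer. J. Math. 87 (1965).
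\bibitem{BHIPR} M. Bennett, D. Hart, A. Iosevich, J. Pakianathan and M. Rudnev, \emph{Group actions and geometric combinatorics in $\F_q^d$}, Forum Math. 29 (2017).
\bibitem{Ber} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987).
\bibitem{BDG} J. Bri\"et, Z. Dvir and S. Gopi, \emph{Outlaw distributions and locally decodable codes}, Theory Comput. 15 (2019).
\bibitem{CGS} P. Candela, D. Gonz\'alez-S\'anchez and B. Szegedy, \emph{The Jamneshan--Tao conjecture for finite abelian groups of bounded rank}, arXiv:2601.08810.
\bibitem{CS} P. Candela and O. Sisask, \emph{Convergence results for systems of linear forms on cyclic groups, and periodic nilsequences}, SIAM J. Discrete Math. 28 (2014).
\bibitem{CSz} P. Candela and B. Szegedy, \emph{Regularity and inverse theorems for uniformity norms on compact abelian groups and nilmanifolds}, J. Reine Angew. Math. 789 (2022).
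\bibitem{CHISU} D. Covert, D. Hart, A. Iosevich, S. Senger and I. Uriarte-Tuero, \emph{A Furstenberg--Katznelson--Weiss type theorem on $(d+1)$-point configurations in sets of positive density in finite field geometries}, Discrete Math. 311 (2011).
\bibitem{E73} P. Erd\H{o}s, R. L. Graham, P. Montgomery, B. L. Rothschild, J. Spencer and E. G. Straus, \emph{Euclidean Ramsey theorems I}, J. Combin. Theory Ser. A 14 (1973).
\bibitem{FK} H. Furstenberg and Y. Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Analyse Math. 34 (1978).
\bibitem{Gra} R. L. Graham, \emph{Recent trends in Euclidean Ramsey theory}, Discrete Math. 136 (1994).
\bibitem{GT10} B. Green and T. Tao, \emph{An arithmetic regularity lemma, an associated counting lemma, and applications}, in: An Irregular Mind, Bolyai Soc. Math. Stud. 21 (2010).
\bibitem{GT12} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012); erratum, 179 (2014).
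\bibitem{IR} A. Iosevich and M. Rudnev, \emph{Erd\H{o}s distance problem in vector spaces over finite fields}, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{KT} J. Katz and L. Trevisan, \emph{On the efficiency of local decoding procedures for error-correcting codes}, Proc. 32nd ACM STOC (2000).
\bibitem{Lei} A. Leibman, \emph{Pointwise convergence of ergodic averages for polynomial actions of $\Z^d$ by translations on a nilmanifold}, Ergodic Theory Dynam. Systems 25 (2005).
\bibitem{LMP} N. Lyall, \'A. Magyar and H. Parshall, \emph{Spherical configurations over finite fields}, Amer. J. Math. 142 (2020).
\bibitem{MS} \'A. Magyar and W. Sun, \emph{Spherical point configurations in sets of positive density}, arXiv:2612.46769.
\bibitem{Moore} C. C. Moore, \emph{Decomposition of unitary representations defined by discrete subgroups of nilpotent groups}, Ann. of Math. 82 (1965).
\bibitem{Pal} D. P\'alv\"olgyi, \emph{A cyclic non-Ramsey heptagon}, arXiv:2609.23327.
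\bibitem{Par} H. Parshall, \emph{Simplices over finite fields}, Proc. Amer. Math. Soc. 145 (2017).
\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.
\bibitem{Sun} W. Sun, \emph{Spherical higher order Fourier analysis over finite fields IV: an application to the Geometric Ramsey Conjecture}, arXiv preprint, December 2023.
\bibitem{TZ} T. Tao and T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. 2016:13.
\end{thebibliography}

\end{document}
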